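\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\DJ{{\hbox{D\kern-.8em\raise.15ex\hbox{--}\kern.35em}}}
\newcommand{\GS}{\operatorname{GS}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[Nearly Hadamard matrices]
{Nearly Hadamard matrices exist in all large orders divisible by $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every large multiple $n$ of $4$ we construct a $\{\pm1\}$-matrix of
order $n$ in which almost all pairs of rows are orthogonal and whose
determinant is at least $(1-n^{-1/30})\,n^{n/2}$. Thus Hadamard's
determinant bound is asymptotically attained along all multiples of $4$.
\end{abstract}

\maketitle
\noindent 2020 Mathematics Subject Classification 05B20, 15A15, 15B34
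\vskip5mm

A $\{\pm1\}$-matrix $A$ of order $n$ is called a Hadamard matrix if
$AA^T=nI$, and $n$ is then called a Hadamard order. These are the
matrices which give equality in Hadamard's bound $|\det A|\le n^{n/2}$
\cite{Ha}. If $\cD(n)$ denotes the largest determinant of a
$\{\pm1\}$-matrix of order $n$, the Hadamard conjecture asserts that
$\cD(n)=n^{n/2}$ whenever $4\mid n$. Surveys of the conjecture and of the
determinant problem can be found in \cite{BEHO,EKLO,KH}.

Some orders have been settled by computer search, for instance $428$ by
Kharaghani and Tayfeh-Rezaie \cite{KT} and $764$ by \DJ okovi\'c
\cite{DZ}. The general existence theorems of Seberry \cite{Se}, Craigen
\cite{Cr2} and their successors require $n$ to be divisible by a high
power of $2$. For an arbitrary multiple $n$ of $4$ there are several
approximate results. Young \cite{Yo} has recently constructed
$n-O(n^{3/4})$ mutually orthogonal rows, and Alexeev, Jasper and Mixon
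\cite{AJM} have constructed $\{\pm1\}$-matrices with condition number
$1+o(1)$. Neither statement determines $\cD(n)$ up to a constant factor.
Brent, Osborn and Smith \cite{BOS} proved that
$\cD(n)/n^{n/2}\ge(1-o(1))(2/\pi\mathrm{e})^{j/2}$, where $n-j$ is the
largest Hadamard order not exceeding $n$. Unless $n$ is itself known to be
a Hadamard order, one must take $j\ge4$, and this bound is below $0.055$.
We shall show that the ratio tends to $1$.

Throughout, $\|A\|^2$ is the sum of the squares of the entries of $A$.

\begin{theorem}
For every sufficiently large multiple $n$ of $4$ there is a
$\{\pm1\}$-matrix $A$ of order $n$ such that
\[ \|AA^T-nI\|^2\le n^{2-1/30}\qquad\text{and}\qquad
|\det A|\ge(1-n^{-1/30})\,n^{n/2}. \]
In particular, $\cD(n)\sim n^{n/2}$ as $n\to\infty$ through all multiples
of $4$.
\end{theorem}

As $AA^T$ is an integer matrix, all but $n^{2-1/30}$ pairs of rows of $A$
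are exactly orthogonal. The hypothesis $4\mid n$ is necessary for both
assertions. If $4\nmid n$, then no three rows are mutually orthogonal, so
by Mantel's theorem at least about half of the pairs are not orthogonal.
Moreover, the bounds of Barba, Ehlich and Wojtas (see \cite{BEHO}) then
give $\cD(n)\le(\sqrt{2/\mathrm{e}}+o(1))\,n^{n/2}$. The theorem is thus
an asymptotic form of the Hadamard conjecture with the same congruence
condition. It does not prove the conjecture itself.

The difficulty is the residue of $n$ modulo a large power of $2$. We
realize this residue in a small matrix obtained from the Goethals--Seidel
array. We then enlarge that matrix in $O(\log n)$ steps, in such a way
that its error is never multiplied. During these steps the residue is
carried by a few groups of sparse rows and columns, and at the end a Paley
matrix converts these into rows and columns of signs.

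\medskip

We call a $\{\pm1\}$-matrix a \emph{sign matrix}, and $H_t$ denotes a
Hadamard matrix of order $t$. Besides Kronecker products we use three
known facts.
\begin{enumerate}
\item[(a)] If $g=2^i10^j$ with $i,j\ge0$, there is a Golay pair of length
$g$, that is, two polynomials $P,Q$ of degree $g-1$ with coefficients
$\pm1$ such that $P(\zeta)P(\zeta^{-1})+Q(\zeta)Q(\zeta^{-1})=2g$
\cite{Go,Tu}.
\item[(b)] If $p\equiv3\pmod4$ is prime, then $p+1$ is a Hadamard order
\cite{Pa}.
\item[(c)] If $q$ is a sufficiently large power of $2$ and
$qx^{3/5}\le y<x$, then every odd residue class modulo $q$ contains a
prime in the interval $(x-y,x]$ \cite[Corollary 3.1 and (3.2)]{TZ}.
\end{enumerate}

The first lemma is also known. The use of sums of Golay lengths goes back
to Craigen \cite{Cr2}, and the greedy argument appears in the proof of
\cite[Lemma 2]{Yo}, which refers to work of Mark and of Kolpakov. We
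include a proof for completeness.

\begin{lemma}\label{L:K}
There is a power of two $K=K(n)$, with $\log n\le K\le n^{o(1)}$, such
that every positive multiple of $K/2$ not exceeding $n$ is a Hadamard
order.
\end{lemma}

\begin{proof}
Since $\log10/\log2$ is irrational, the ratio of consecutive numbers of
the form $2^i10^j$ tends to $1$. Hence there is a power of two
$u=o(\log n)$ such that the greedy algorithm writes every $m\le n$ as a
sum of at most $u/2$ of these numbers. We may assume that $2^u\ge\log n$.
Place the corresponding Golay pairs on consecutive intervals which
partition $\Z_m$. For each row of $H_{u/2}$, add up the first members of
the pairs with the signs of that row, and do the same with the second
members. We obtain circulant sign matrices $A_1,\ldots,A_u$ of order $m$
with $\sum A_iA_i^T=umI$.

The Jordan--Wigner matrices
\[ c_i=\begin{pmatrix}1&0\\0&-1\end{pmatrix}^{\otimes(i-1)}\otimes
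\begin{pmatrix}0&1\\0&0\end{pmatrix}\otimes I_2^{\otimes(u-i)} \]
satisfy $c_ic_j+c_jc_i=0$ and $c_ic_j^T+c_j^Tc_i=\delta_{ij}I$. Therefore
the symmetric matrix $\sum(c_i\otimes A_i+c_i^T\otimes A_i^T)$ has square
$umI$. Index its $m\times m$ blocks by $x,y\in\F_2^u$. The block $(x,y)$
is a sign matrix if $x+y$ is a unit vector, and is zero otherwise. Take a
linear map $\F_2^u\to\F_2^{\log_2u}$ which sends the $u$ unit vectors to
distinct elements. Each block row has exactly one non-zero block in each
fibre of this map. Multiplying the block columns of each fibre by
$H_{2^u/u}\otimes I_m$ gives a Hadamard matrix of order $2^um$. Take
$K=2^{u+1}$.
\end{proof}

Let $A$ be a real square matrix of order $N$ with singular values
$\sigma_i$. Its \emph{defect} is its distance from the orthogonal group,
\[ d(A)=\min_{OO^T=I}\|A-O\|=\Bigl(\sum(\sigma_i-1)^2\Bigr)^{1/2}. \]
It is unchanged by orthogonal transformations of the rows or of the
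columns. We use without comment the relations
\begin{gather*}
d(A)\le d(B)+\|A-B\|,\qquad d(A\oplus B)^2=d(A)^2+d(B)^2,\\
d(A)\le\|AA^T-I\|,\qquad
d(\lambda A)\le\lambda\,d(A)+|\lambda-1|\sqrt N\quad(\lambda>0).
\end{gather*}

A \emph{selector} is a $\{0,\pm1\}$-matrix with exactly one non-zero entry
in each column. A \emph{frame} with \emph{core order} $M$ and $s\ge0$
\emph{borders}, of \emph{widths} $a_1,\ldots,a_s$, is a matrix
\[ F=\frac1{\sqrt M}\begin{pmatrix}
S&\sqrt{a_1}\,B_1&\cdots&\sqrt{a_s}\,B_s\\
\sqrt{a_1}\,C_1&0&\cdots&0\\
\vdots&\vdots&&\vdots\\
\sqrt{a_s}\,C_s&0&\cdots&0\end{pmatrix}, \]
where the core $S$ is a sign matrix of order $M$, and $C_i$ and $B_i^T$
are $a_i\times M$ selectors. The pair $(B_i,C_i)$ is the $i$th border. Our
aim is a frame with core order $n$, no borders and small defect. The next
three lemmas create, absorb and combine borders.

\begin{lemma}\label{L:kron}
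Let $k\ge1$ and $s\ge0$. If $e$ and $k+s$ are Hadamard orders, there is a
frame with core order $M=ek$, with $s$ borders of width $e$, and with
defect at most $2se/\sqrt M$.
\end{lemma}

\begin{proof}
In $H_{k+s}\otimes H_e$, multiply each of the last $s$ block rows on the
left, and each of the last $s$ block columns on the right, by the
orthogonal matrix $H_e^T/\sqrt e$. Outside the lower right corner of order
$se$, their blocks become $\pm\sqrt e\,I$. The corner has norm $se$.
Replace it by zero and divide by $\sqrt M$. With $N=M+se$, the defect is
at most $se/\sqrt M+(\sqrt{N/M}-1)\sqrt N\le2se/\sqrt M$.
\end{proof}

\begin{lemma}\label{L:absorb}
Let $F$ be a frame with core order $M$ and total border width $w$. Choose
some borders whose widths are Hadamard orders, and let $f$ be their total
width. Then there is a frame with core order $M+f$, whose widths are those
of the remaining borders, and whose defect is at most $d(F)+2w/\sqrt M$.
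\end{lemma}

\begin{proof}
Consider $\sqrt M\,F$. For each chosen border $(B,C)$, of width $a$,
multiply its rows and its columns by $H_a/\sqrt a$. This produces the sign
matrices $H_aC$ and $BH_a$, which we join to the core. Fill the new
$f\times f$ corner of the core with ones. Extend the selectors of each
remaining border arbitrarily to the $f$ new rows and columns of the core.
The inserted entries have squared norm $f^2+2f(w-f)\le w^2$. Finally,
changing the normalizing factor from $M^{-1/2}$ to $(M+f)^{-1/2}$
increases the defect by at most $\sqrt{M+w}-\sqrt M\le w/\sqrt M$.
\end{proof}

Suppose that we have an array of frames $F_{pq}$, where $0\le p,q<t$. A
\emph{bundle} is a set of $t$ borders, taken from $t$ frames no two of
which have the same $p$ or the same $q$. For Hadamard matrices without
borders, the following construction is a case of Craigen's weaving
\cite{Cr1}.

\begin{lemma}\label{L:weave}
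Let $t$ be a Hadamard order and let $F_{pq}$, $0\le p,q<t$, be frames with
the same core order $M$. Suppose that the set of all their borders is
partitioned into bundles. Then there is a frame $F$ with core order $t^2M$
and with one border for each bundle, whose width is the sum of the widths
in that bundle, such that
\[ d(F)\le\Bigl(\sum_{p,q}d(F_{pq})^2\Bigr)^{1/2}
+\Bigl(2\sum\frac{(a-\bar a)^2}{\bar a}\Bigr)^{1/2}. \]
The second sum is over all borders of all the $F_{pq}$, with $a$ the width
of the border and $\bar a$ the mean width in its bundle.
\end{lemma}

\begin{proof}
Write $H_t=(\eta_{uv})$, and let $S_{pq}$ be the core of $F_{pq}$. The
core of $F$ has rows $(p,x,u)$, columns $(q,y,v)$ and entries
\[ \eta_{uq}\,\eta_{vp}\,S_{pq}(x,y),\qquad 0\le u,v<t. \]
Let $(B,C)$ be a border of $F_{pq}$. Row $i$ of $C$ gives a new row, with
entries $\eta_{vp}C(i,y)$ in the columns $(q,y,v)$ for this $q$, and zeros
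elsewhere. Column $i$ of $B$ gives a new column, with entries
$\eta_{uq}B(x,i)$ in the rows $(p,x,u)$ for this $p$, and zeros elsewhere.
A bundle meets each $p$ and each $q$ exactly once. Hence its $t\bar a$ new
rows form a selector, and its $t\bar a$ new columns form the transpose of
a selector. These are the borders of $F$.

For each $(p,x)$, replace the $t$ rows $(p,x,u)$ by their combinations
with coefficients $\eta_{uq'}/\sqrt t$, and label these $(p,x,q')$.
Similarly combine the columns $(q,y,v)$ with coefficients
$\eta_{vp'}/\sqrt t$, and label these $(q,y,p')$. These transformations
are orthogonal. The entries of the core become
$t\,\delta_{pp'}\delta_{qq'}S_{pq}(x,y)$, and the entries arising from
$(B,C)$ become $\sqrt t\,\delta_{qq'}B(x,i)$ and
$\sqrt t\,\delta_{pp'}C(i,y)$. Taking account of the factors
$\sqrt{t\bar a}$ and $(t^2M)^{-1/2}$, we see that $F$ has become the
direct sum of the $F_{pq}$, except that each factor $\sqrt a$ is replaced
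by $\sqrt{\bar a}$. Since $\|B\|^2=\|C\|^2=M$ and
$(\sqrt a-\sqrt{\bar a})^2\le(a-\bar a)^2/\bar a$, the estimate follows.
\end{proof}

From now on $n$ is a sufficiently large multiple of $4$, and $K$ is as in
Lemma~\ref{L:K}. Define a power of two $X$ and an integer $\nu$ by
\[ X^{29}\le n<(2X)^{29},\qquad n+4\nu\equiv0\pmod K,\qquad
1\le\nu\le K/4. \]
Then $K=X^{o(1)}$, and $K$ divides $X$. We write $x\lesssim y$ if
$x\le K^cy$ for an absolute constant $c$. Let $\delta(M,a)$ be the least
defect of a frame with core order $M$ and exactly $\nu$ borders, each of
width $a$.

If $j\ge0$ and $M+j$ is a Hadamard order, then
\begin{multline}\label{E:double}
\delta(4M+2j,\,a+e)\le\delta(M,a)+\delta(M,e)\\
+O\Bigl(\frac{K|a-e|}{\sqrt{a+e}}+\frac{K(a+e)+j}{\sqrt M}\Bigr).
\end{multline}
To see this, let $F_{00}$ and $F_{11}$ attain $\delta(M,a)$ and
$\delta(M,e)$. Let $F_{01}=F_{10}$ be a frame with core order $M$ and $j$
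borders of width $1$, given by Lemma~\ref{L:kron}. Pair the borders of
$F_{00}$ with those of $F_{11}$, and those of $F_{01}$ with those of
$F_{10}$. Apply Lemma~\ref{L:weave} with $t=2$, and absorb the $j$ borders
of width $2$ by Lemma~\ref{L:absorb}. (The use of two bordered blocks next
to two smaller ones is suggested by Miyamoto's construction \cite{Mi}.)

\begin{lemma}\label{L:even}
If $M$ and $e$ are positive multiples of $K$ and $4Ke\le M\le n$, then
$\delta(M,e)\lesssim e/\sqrt M$.
\end{lemma}

\begin{proof}
Let $k$ be the largest multiple of $K$ for which $M'=(k-\nu)e/2$ is at
most $M/4$, and put $j=(M-4M')/2$. Then $M'\ge M/8$ and $0\le j\le Ke$.
The numbers $e/2$, $k$ and $M'+j$ are Hadamard orders by Lemma~\ref{L:K}.
Lemma~\ref{L:kron} gives $\delta(M',e/2)\le\nu e/\sqrt{M'}$. Now apply
\eqref{E:double} to $M'$, with both widths equal to $e/2$.
\end{proof}

Call a pair $(M,a)$ of positive integers \emph{admissible} if
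\[ M\le n,\qquad M\equiv0\pmod K,\qquad a\equiv-4\pmod K. \]
For such a pair $M+\nu a\equiv n\pmod K$. The next lemma passes from one
admissible pair to a whole range of larger ones. The constant implied in
its conclusion depends on those in its hypotheses; we shall apply it
twice.

\begin{lemma}\label{L:zoom}
Let $(M,a)$ and $(M',a')$ be admissible and let $L\ge1$ be an integer.
Suppose that $X\le a\lesssim\sqrt{M/X}$ and
\[ 0\le4^{-L}M'-M\lesssim\sqrt{M/X},\qquad
0\le2^{-L}a'-a\lesssim\sqrt{a/X}. \]
Then $\delta(M',a')-\delta(M,a)\lesssim X^{-1/2}$.
\end{lemma}

\begin{proof}
Put $(M_0,a_0)=(M,a)$. For $1\le l\le L$, let $M_l$ be the largest
multiple of $K$ not exceeding $4^{l-L}M'$, and let $a_l$ be the largest
integer congruent to $-4$ modulo $K$ not exceeding $2^{l-L}a'$. Thus
$(M_L,a_L)=(M',a')$. For $0\le l<L$ put
\[ j_l=(M_{l+1}-4M_l)/2,\qquad e_l=a_{l+1}-a_l. \]
Then $j_l$ is a non-negative multiple of $K/2$, so $M_l+j_l$ is a Hadamard
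order, and $e_l$ is a multiple of $K$.

For $l\ge1$ both $j_l$ and $|e_l-a_l|$ are at most $2K$. For $l=0$ the
hypotheses give $j_0\lesssim\sqrt{M/X}$ and
$|e_0-a_0|\lesssim\sqrt{a/X}$. Moreover $M_l\sim4^lM$ and
$a_l\sim e_l\sim2^la$, uniformly in $l$, and so
$(a_l+e_l)/\sqrt{M_l}\lesssim X^{-1/2}$. Lemma~\ref{L:even} therefore
applies and gives $\delta(M_l,e_l)\lesssim X^{-1/2}$. By \eqref{E:double},
\[ \delta(M_{l+1},a_{l+1})-\delta(M_l,a_l)\lesssim X^{-1/2} \]
uniformly in $l$. Sum over $l$ and use $L\le\log n\le K$.
\end{proof}

We still need one admissible pair to start from. Let $z$ and $R$ be the
permutation matrices, indexed by $\Z_m$, with ones in the positions
$(x,x+1)$ and $(x,-x)$ respectively. The circulants are the polynomials in
$z$, and they satisfy $RA=A^TR$. For circulants $A_1,\ldots,A_4$, the
Goethals--Seidel array \cite{GS}
\[ \GS(A_1,A_2,A_3,A_4)=\begin{pmatrix}
A_1&A_2R&A_3R&A_4R\\
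-A_2R&A_1&A_4^TR&-A_3^TR\\
-A_3R&-A_4^TR&A_1&A_2^TR\\
-A_4R&A_3^TR&-A_2^TR&A_1\end{pmatrix} \]
has Gram matrix $I_4\otimes\sum A_iA_i^T$. Let $m=g+r$ with $r\ge1$, let
$P,Q$ be a Golay pair of length $g$ evaluated at $z$, and put
$E=z^g+\cdots+z^{m-1}$. Then
\begin{equation}\label{E:H}
H=\GS(P+E,\,P-E,\,Q+E,\,Q-E)
\end{equation}
is a sign matrix, and $HH^T-4mI=4I_4\otimes(EE^T-rI)$. Each row of
$EE^T-rI$ has fewer than $2r$ non-zero entries, each of size at most $r$.
Hence
\begin{equation}\label{E:dH}
d\bigl(H/\sqrt{4m}\bigr)=O\bigl(r^{3/2}m^{-1/2}\bigr).
\end{equation}
For $r=1$ we recover the fact that $4(g+1)$ is a Hadamard order \cite{Tu}.
The main point of the proof is that $X$ rows of $H$ can be exchanged for a
selector at little cost.

\begin{lemma}\label{L:cut}
Let $m=X^7+r$ with $1\le r\lesssim X^2$. There are a $(4m-X)\times4m$ sign
matrix $S$ and an $X\times4m$ selector $C$ such that
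\[ \frac1{\sqrt{4m}}\begin{pmatrix}S\\ \sqrt X\,C\end{pmatrix} \]
has defect $\lesssim X^{-1/2}$.
\end{lemma}

\begin{proof}
Take $H_2=\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ and
$\Delta(\zeta)=\diag(1,\zeta)$. For a power of two $\ell$, form the
Golay--Rudin--Shapiro product
\[ W_\ell(\zeta)=H_2\,\Delta(\zeta)\,H_2\,\Delta(\zeta^2)\,H_2\,
\Delta(\zeta^4)\cdots\Delta(\zeta^{\ell/2})\,H_2. \]
Its entries have degree $\ell-1$ and coefficients $\pm1$, and
\[ W_\ell(\zeta)W_\ell(\zeta^{-1})^T=2\ell I,\qquad
\det W_\ell(\zeta)=\pm2\ell\,\zeta^{\ell-1}. \]
Put $g=X^7$ and $h=X/2$. By these two identities, the first block row
$(P,Q)$ of $W_g(z)$ is a Golay pair, and the second is
$\pm z^{g-1}(-Q^T,P^T)$. We index the rows and columns of matrices of
order $2m$ by pairs $(x,\alpha)$, where $x\in\Z_m$, and $\alpha\in\{0,1\}$
indicates the block.

Define $H$ by \eqref{E:H} with this pair. By \eqref{E:dH}, the defect of
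$H/\sqrt{4m}$ is $\lesssim X^{-1/2}$. Write $H=G+G'$, where
$G=\GS(P,P,Q,Q)$ and each row of $G'$ has $4r$ non-zero entries, all
$\pm1$. We shall apply two orthogonal transformations, each involving only
$O(X)$ rows. We first describe their effect on $G$.

Let $G_1,\ldots,G_4$ be the block rows of $G$, and let $V$ be the selector
\[ V=\begin{pmatrix}I&R&0&0\\0&0&R&R\end{pmatrix}. \]
Then $G_1=(P,Q)V$, and a direct calculation gives
\begin{align*}
\tfrac12\bigl(R(G_3+G_4)+(G_3-G_4)\bigr)
&=(-Q^T,-Q^TR,P^TR,P^TR)\\
&=(-Q^T,P^T)V,\\
\tfrac12\bigl(R(G_3+G_4)-(G_3-G_4)\bigr)&=(-Q^T,Q^TR,-P,P).
\end{align*}
The passage from $G_3,G_4$ to these two block rows is orthogonal, and it
mixes only rows with indices $x$ and $-x$. We may therefore perform it
just for the indices $\pm(x+g-1)$ with $-h<x<h$. Each new row has entries
$\pm1$ apart from $4r$ zeros. After sign changes if necessary, the matrix
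now contains the rows $(x,\alpha)$ of $W_g(z)V$ for all $-h<x<h$ and
$\alpha=0,1$. This is the first transformation.

For the second, factor $W_g(z)=UZ$, where
\[ U=W_h(z),\qquad Z=\Delta(z^h)\,W_{g/X}(z^X). \]
In each of its two halves, the row $(y,\beta)$ of $Z$ has entries $\pm1$
on the progression
\begin{equation}\label{E:prog}
y+\beta h+iX,\qquad0\le i<g/X,
\end{equation}
and zeros elsewhere. Remove $0,1,\ldots,h-1$ from the cycle $\Z_m$, and
let $z'$ be the shift along the remaining cycle, in which $h$ follows
$-1$. Let $U'$ be the direct sum of $\sqrt X\,I$, on the indices
$(x,\alpha)$ with $0\le x<h$, and of $W_h(z')$, on all other indices. Then
$UU^T=U'U'^T=XI$. The row $(x,\alpha)$ of $U$ involves only the indices
$x,\ldots,x+h-1$, so it agrees with that of $U'$ unless $-h<x<h$. Hence
the orthogonal matrix $U'U^T/X$ acts only on the indices $(x,\alpha)$ with
$-h<x<h$. We apply it to the rows of $W_g(z)V$ found above, and they
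become the corresponding rows of $U'ZV$.

For $0\le x<h$ we obtain $X$ rows of $\sqrt X\,ZV$. Their progressions
\eqref{E:prog} partition $\{0,\ldots,g-1\}$. These rows therefore form
$\sqrt X$ times a selector, except that $4r$ columns are zero.

For $-h<x<0$, the row $(x,\alpha)$ of $U'Z$ is a signed sum of the rows
$(y,\beta)$ of $Z$ with $\beta=0,1$ and
\[ y\in\{x,\ldots,-1\}\cup\{h,\ldots,x+2h-1\}. \]
The numbers $y+\beta h$ form a complete residue system modulo $X$ and lie
in $(-h,3h)$. As sets of integers, their progressions \eqref{E:prog} are
thus disjoint, they cover $[3h,g-h)$, and they lie in $(-h,g+h)$. It
follows that the row $(x,\alpha)$ of $U'ZV$ has entries $\pm1$, apart from
$O(X+r)$ entries of size at most $2$.

Now apply the same transformations to $H$. The rows which are not involved
remain rows of signs. In the $O(X)$ rows which are involved, the
contribution of $G'$ has squared norm $O(Xr)$. After reordering the rows,
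the result differs from a matrix
$\left(\begin{smallmatrix}S\\ \sqrt X\,C\end{smallmatrix}\right)$ of the
required form by a matrix of squared norm $O(X^2+Xr)\lesssim X^3$. As
$m>X^7$, the lemma follows.
\end{proof}

\begin{lemma}\label{L:start}
There is an admissible pair $(M_0,a_0)$ with $M_0\sim8K^2X^7$,
$a_0\sim2KX$ and $\delta(M_0,a_0)\lesssim X^{-1/2}$.
\end{lemma}

\begin{proof}
The numbers $e=X+4$ and $b=2X+4$ are Hadamard orders, by the case $r=1$ of
\eqref{E:H}. Let $k$ be the least multiple of $K$ with $kbe>4X^7+4$, and
define $m$ by $4m+4=kbe$. Lemma~\ref{L:cut} applies to $m$ and gives $S$
and $C$. Put $N=4m-X=e(kb-1)$.

Multiply the first $e$ rows of $H_k\otimes H_b\otimes H_e$ on the left by
$H_e^T/\sqrt e$. They become $\sqrt e\,C'$, where $C'$ is a selector. The
other $N$ rows form a sign matrix $S'$. The matrix
\[ Y=\begin{pmatrix}S&S'\\S&-S'\\ \sqrt b\,C&0\\0&\sqrt b\,C'
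\end{pmatrix} \]
is square, of order $8m+4=2N+b$. An orthogonal transformation of its first
$2N$ rows turns $Y/\sqrt{2N}$ into
\[ \frac1{\sqrt N}\begin{pmatrix}S\\ \sqrt{X+2}\,C\end{pmatrix}\oplus
\frac1{\sqrt N}\begin{pmatrix}S'\\ \sqrt{X+2}\,C'\end{pmatrix}. \]
Here $\sqrt{X+2}$ differs from $\sqrt X$ and from $\sqrt e$ by at most
$X^{-1/2}$. Replacing $N$ in the normalizing factors by $4m$ and $4m+4$
changes the matrix by $O(X/\sqrt m)$ in norm. Hence
$d(Y/\sqrt{2N})\lesssim X^{-1/2}$.

Choose the $b$ columns of $H_k\otimes H_b\otimes H_e$ which correspond to
one fixed column of $H_k$ and one fixed column of $H_e$. On these columns,
each of the first $2N$ rows of $Y$ is, up to sign, a row of $H_b$. Multiply
these columns of $Y$ on the right by $H_b^T/\sqrt b$ and move them to the
end. In the first $2N$ rows they become $\sqrt b\,B$, where $B^T$ is a
selector. Replace the lower right $b\times b$ corner, which has norm $b$,
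by zero, and divide by $\sqrt{2N}$. We obtain a frame $F$ with core order
$2N$, one border of width $b$, and defect $\lesssim X^{-1/2}$.

Since $2N=2e(kb-1)$, Lemma~\ref{L:kron} gives a frame $F'$ with the same
core order, one border of width $2e=b+4$, and defect $O(X^{-5/2})$. Apply
Lemma~\ref{L:weave} with $t=K$, taking $F_{0q}=F$ for $0\le q<\nu$ and
$F_{pq}=F'$ otherwise. As bundles take the $K$ diagonals on which $q-p$ is
constant modulo $K$. This gives $\nu$ borders of width $a_0=K(b+4)-4$, and
$K-\nu$ borders of width $K(b+4)$. The latter width is a Hadamard order,
and we absorb these borders by Lemma~\ref{L:absorb}. The core order
becomes
\[ M_0=2K^2N+(K-\nu)K(b+4), \]
a multiple of $K$. In Lemma~\ref{L:weave} we have $|a-\bar a|\le4$ and
$\bar a\ge b$ for every border, so the defect remains $\lesssim X^{-1/2}$.
\end{proof}

\begin{proof}[Proof of the Theorem]
Lemma~\ref{L:zoom} enlarges the core only by factors close to powers of
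$4$. To reach $n$, we insert between two applications of it one step with
a suitably chosen factor $t^2$.

Take $(M_0,a_0)$ from Lemma~\ref{L:start}. Choose the integer $L$ so that
\[ \tau=2^{-L}\sqrt{n/(X^2M_0)} \]
satisfies $K^4X^4\le\tau<2K^4X^4$. Then $2^L=X^{6+o(1)}$. Let $t$ be the
multiple of $K$ in $(\tau-2K,\,\tau-K]$, and put
\[ y=\frac n{4^Lt^2}=X^2M_0\,\frac{\tau^2}{t^2}. \]
As $\tau^2/t^2-1$ has order of magnitude $K/\tau$, the difference
$y-X^2M_0$ is positive and has order of magnitude $X^5/K$. Let $M_1$ be
the multiple of $K$ in $(y-2K,\,y-K]$, and put $a_1=Xa_0+K-4$. The pair
$(M_1,a_1)$ is admissible, and
\[ 0\le X^{-2}M_1-M_0\le X^3,\qquad0\le X^{-1}a_1-a_0\le1. \]
Lemma~\ref{L:zoom}, with $\log_2X$ in place of $L$, gives
$\delta(M_1,a_1)\lesssim X^{-1/2}$. Since $a_1\lesssim X^2$ and
$M_1\ge X^9$, Lemma~\ref{L:even} gives
$\delta(M_1,a_1+4)\lesssim X^{-5/2}$.

By Lemma~\ref{L:K}, $t$ and $M_1$ are Hadamard orders. Let $F_{00}$ attain
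$\delta(M_1,a_1)$, let $F_{pp}$ attain $\delta(M_1,a_1+4)$ for $0<p<t$,
and let $F_{pq}=H_{M_1}/\sqrt{M_1}$ for $p\ne q$. Apply
Lemma~\ref{L:weave}, with $\nu$ bundles on the main diagonal. For the
admissible pair
\[ M_2=t^2M_1,\qquad a_2=t(a_1+4)-4 \]
we obtain
\[ \delta(M_2,a_2)\lesssim X^{-1/2}+\sqrt t\,X^{-5/2}+a_1^{-1/2}
\lesssim X^{-1/2}. \]
Note that $M_2\ge X^{17}$, that $X^6\le a_2\lesssim X^6$, and that
\begin{equation}\label{E:room}
Kt^2\le4^{-L}n-M_2<2Kt^2.
\end{equation}

We have $2^La_2=X^{12+o(1)}$ and $2^LX^2=X^{8+o(1)}$, and $8/12>3/5$.
Hence (c) provides a prime $p\equiv-5\pmod K$ for which $a=p+1$ satisfies
\[ 0\le2^{-L}a-a_2\le X^2\le\sqrt{a_2/X}. \]
By (b), $a$ is a Hadamard order. Put $M=n-\nu a$. By the choice of $\nu$,
the pair $(M,a)$ is admissible. Since $4^{-L}\nu a=X^{o(1)}<Kt^2$, it
follows from \eqref{E:room} that
\[ 0\le4^{-L}M-M_2<2Kt^2\lesssim X^8\le\sqrt{M_2/X}. \]
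Lemma~\ref{L:zoom} now gives $\delta(M,a)\lesssim X^{-1/2}$. Absorb all
$\nu$ borders by Lemma~\ref{L:absorb}, at a cost of
$2\nu a/\sqrt M=X^{-5/2+o(1)}$. The result is $A/\sqrt n$, where $A$ is a
sign matrix of order $n$. Its defect $\varepsilon$ satisfies
$\varepsilon^2\le n^{-1/29+o(1)}$, and so $9\varepsilon^2\le n^{-1/30}$
for large $n$.

The singular values $\sigma_i$ of $A/\sqrt n$ satisfy
$|\sigma_i-1|\le\varepsilon\le1/2$. Hence
\[ \|AA^T-nI\|^2=n^2\sum(\sigma_i^2-1)^2\le9n^2\varepsilon^2
\le n^{2-1/30}. \]
Since $A$ is a sign matrix, $\sum(\sigma_i^2-1)=0$. The inequality
$\log(1+x)\ge x-x^2$, valid for $|x|\le1/2$, therefore gives
\[ \log\frac{|\det A|}{n^{n/2}}=\sum\log\sigma_i\ge
\sum\Bigl(\frac{\sigma_i^2-1}2-\frac32(\sigma_i-1)^2\Bigr)
=-\frac32\,\varepsilon^2. \]
Thus $|\det A|\ge(1-n^{-1/30})\,n^{n/2}$.
\end{proof}

We have not tried to optimize the exponent $1/30$. No adjustment of the
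parameters in these estimates will give defect zero, since they discard
the corners of the frames and combine borders of unequal widths.

\end{document}
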